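# Unique continuation fails for the p-Laplacian with smooth coefficients in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and let $p\ne2$ be close to $2$. We construct a nonzero solution of $-\Delta_pu+V|u|^{p-2}u=0$ in $\mathbb R^d$, with $V\in C^\infty$, that vanishes on a half-space. We also construct a smooth Riemannian metric on $\mathbb R^d$ with a nonzero $p$-harmonic function that vanishes on a half-space.

## 1. Introduction

Pinchover and Tintarev [PT] extended much of the positivity theory of Schrödinger operators to
$$-\Delta_pu+V|u|^{p-2}u=0,\qquad V\in L^\infty_{\rm loc}.\tag{1.1}$$
Two basic linear principles have resisted extension to $p\neq2$. One is the strong comparison principle, whose absence limits the results of [PT]. The other is unique continuation: must a solution that vanishes on an open set vanish identically?

**Previous results.**

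- For $p=2$, unique continuation holds with Lipschitz leading coefficients and bounded potentials; see [GL].
- For $d=2$, it holds for $p$-harmonic functions (Alessandrini, Bojarski–Iwaniec, Manfredi; see [A, Man]) and with Lipschitz weights [GK, GKS]. Mercuri [Me] recently proved it for (1.1) in the plane, for all $p>1$, and for axially symmetric solutions in higher dimensions.
- For $d\ge3$ and $p\ne2$, the question has remained open [A, Me]. Conditional results based on frequency functions appear in [GM, Z].
- The known counterexamples have rough coefficients: Pliś [Pl] and Miller [Mi] for linear equations, and Martio [Mar] for $p=d$.

We show that the nonlinearity can destroy unique continuation when the coefficients are smooth. Write points as $(t,x)\in\mathbb R\times\mathbb R^{d-1}$.

**Theorem 1.** There is $\varepsilon_0>0$ such that the following hold for $0<|p-2|<\varepsilon_0$ and $d\ge3$.

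**(a)** There are a real $V\in C^\infty(\mathbb R^d)$ and a weak solution $u\in C^1(\mathbb R^d)$ of (1.1) such that
$$u=0\ \text{ for }t\ge0,\qquad u(t,\cdot)\not\equiv0\ \text{ for every }t<0.\tag{1.2}$$

**(b)** There are a $C^\infty$ Riemannian metric $\mathbf g$ on $\mathbb R^d$ and a $p$-harmonic function $u\in C^1$ on $(\mathbb R^d,\mathbf g)$ satisfying (1.2).

Both $V$ and $\mathbf g-\mathrm{Id}$ are supported in $\{-1\le t\le0\}$, and can be taken arbitrarily small in any prescribed $C^m$ norm.

By the results above, (a) is false for $p=2$ and false for $d=2$. The mechanism is a new property of the flat equation.

**Theorem 2.** For the same $p$, there are $\gamma>0$ and a nonzero Euclidean $p$-harmonic function $u$ on $\mathbb R^3$, doubly periodic in $x$, such that $e^{\gamma t}u\to0$ exponentially both as $t\to+\infty$ and as $t\to-\infty$.

Thus the three-lines inequality $m(0)^2\le C\,m(-T)\,m(T)$, where $m(t)=\sup_x|u(t,x)|$, fails for every constant $C$.

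We do not settle unique continuation for the flat equation $\Delta_pu=0$, and we do not treat $p$ far from $2$. Theorem 1 does show that, for these $p$, no proof for the flat equation can be stable under small smooth perturbations.

**Method.** For $p$ near $2$, the amplitudes of harmonic waves of almost equal frequency obey an ordinary differential equation. We find a chain of heteroclinic orbits of this equation along which the frequency increases (§§2–3). We realize the chain by exact $p$-harmonic functions (§§4–5), and then glue infinitely many rescaled copies (§6).

The layered construction follows the pattern of [Pl, Mi]. The use of a heteroclinic chain in a resonant system, realized by an arithmetic choice of frequencies, is in the spirit of [CKSTT]. The single-wave solutions are those of Wolff [W].

## 2. The amplitude system

A *wave* consists of a direction $\eta_i\in S^1$ and a detuning $\kappa_i\in\mathbb R$. Different waves may have the same data. Given finitely many waves, let $\langle\cdot\rangle$ denote the mean over independent uniform phases $\theta_i$. Define vectors in $\mathbb R^3$ by
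$$v_i=(\cos\theta_i,\ \eta_i\sin\theta_i),\qquad v_i^*=(\cos\theta_i,\ -\eta_i\sin\theta_i),\qquad v=\sum a_iv_i .$$
The *amplitude system* is
$$\dot a_i=-\kappa_ia_i+X_i(a),\qquad X_i(a)=\langle\log|v|\ v\cdot v_i^*\rangle.\tag{2.1}$$
Since $\langle v_j\cdot v_i^*\rangle=0$ for all $i,j$, the field $X$ is homogeneous of degree one. So (2.1) induces a vector field $Z$ on the unit sphere. Equilibria and orbits always refer to $Z$.

**Lemma 1.**

1. $X$ is locally $C^{1,1/4}$, jointly in $a\ne0$ and the directions.
2. $X_i$ is odd in $a_i$ and even in the other amplitudes. If all directions coincide, then $X=0$.
3. Let $P$ and $H$ be the gradient and Hessian at the origin of $e^{-t}\sum a_j\cos(\eta_j\cdot x+\theta_j)$. Then
$$\langle|P|^{-2}H[P,P]\cos\theta_i\rangle=\tfrac12a_i+X_i(a).$$

*Proof.* (1) The map $\Phi(v)=v\log|v|$ satisfies
$$|D\Phi(v)-D\Phi(\tilde v)|\le C|v-\tilde v|^{1/4}\big(|v|^{-1/4}+|\tilde v|^{-1/4}\big).$$
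Also $|v|\ge|f|$, where $f=\sum a_j\cos\theta_j$. Integrating first in the phase with the largest amplitude gives $\langle|f|^{-1/4}\rangle\le C|a|^{-1/4}$.

(2) For the parities, shift one phase by $\pi$. For the last claim, average over a common shift of all phases.

(3) Put $\nabla=\sum\eta_j\partial_{\theta_j}$. Then $\Delta f=-f$ and $|P|^{-2}H[P,P]=f+\nabla f\cdot\nabla\log|v|$. Multiply by $\cos\theta_i$ and integrate by parts, after regularizing the logarithm. ∎

**Lemma 2.** Consider two waves with amplitudes $(1,r)$, $r>0$. Let $c=\eta_1\cdot\eta_2$ and $s^2=1-c^2>0$, and put $n(r)=X_1(1,r)$. Then
$$X_2-rX_1=(1-r^2)D(r),\qquad D(r)\ge\frac{s^2r}{4(1+r)^2},\qquad 0<n(r)<\frac{s^2}4=n(\infty).$$
Near $0$, the function $n$ is analytic and $n(r)=s^2r^2/8+O(r^4)$.

*Proof.* Put $\psi=\theta_1-\theta_2$ and $\chi=\theta_1+\theta_2$. Then
$$G:=|v|^2=1+r^2+r(1+c)\cos\psi+r(1-c)\cos\chi.$$
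We have $X_1=D_0+rD$ and $X_2=rD_0+D$, where integration by parts gives, for $r\ne1$,
$$D_0=\tfrac12\langle\log G\,\cos\psi\cos\chi\rangle=-\tfrac12s^2r^2\Big\langle\frac{\sin^2\psi\sin^2\chi}{G^2}\Big\rangle,$$
$$D=\tfrac14\big\langle\log G\,\big((1-c)\cos\psi+(1+c)\cos\chi\big)\big\rangle=\frac{s^2r}4\Big\langle\frac{\sin^2\psi+\sin^2\chi}G\Big\rangle.$$
This proves the claims about $D$.

Write $\sin^2\psi=\sin^2\psi\,(2\sin^2\chi+\cos2\chi)$ and integrate the last term by parts. Treat $\sin^2\chi$ symmetrically. We obtain
$$n(r)=\frac{s^2r^2}{16}\,\mathbb E\Big[\frac3G+\frac{r^2-1}{G^2}\Big],$$
where $\mathbb E$ has density $4\sin^2\psi\sin^2\chi$.

Now $G$ is a convex combination of $1+r^2+2r\cos\psi$ and $1+r^2+2r\cos\chi$. For $r<1$, Jensen's inequality and two elementary integrals give
$$(1+r^2)^{-1}\le\mathbb EG^{-1}<1,\qquad \mathbb EG^{-2}<(1-r^2)^{-1}.$$
Hence $s^2r^2/32\le n\le3s^2/16$ for $r\le1$. For $r>1$, use $G(r)=r^2G(1/r)$ to get $0<n<s^2/4$. The behavior at $0$ and $\infty$ follows from the formula. ∎

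A *state* is a finite set of waves together with a hyperbolic equilibrium whose amplitudes are positive, one of them exceeding the sum of the others. Since $|v_i|=1$, the vector $v$ never vanishes at a state. A single wave is a state.

A *connection* $S\to S'$ is an orbit from $S$ to $S'$ in the system formed by the waves of both states. We require that both equilibria be hyperbolic in that system, and that $W^u(S)$ and $W^s(S')$ be transverse along the orbit. Transversality is automatic when $S'$ is a sink.

By Lemma 1, a finite chain of connections persists under small changes of all directions and detunings.

**Proposition A.** There is a finite chain of connections from a single wave to a single wave with strictly larger detuning.

## 3. Proof of Proposition A

We first replace the dominant wave by one with larger detuning, with the help of a small auxiliary wave (Lemma 4). We then remove the auxiliary wave at arbitrarily small cost (Lemma 3).

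### 3.1. Expansion around a dominant wave

Let wave $0$, the *carrier*, have direction $(1,0)$. For the other waves write
$$\eta_i=(c_i,s_i),\qquad b_i=a_i/a_0,\qquad \lambda_i=2s_i^2-8(\kappa_i-\kappa_0),$$
and assume $\sum|b_i|\le0.99$. Put $v'=\sum b_iv_i=(\operatorname{Re}\zeta,\operatorname{Im}\zeta,\nu)$.

Let $K\geq1$ be the larger root of $(K-1)(K-|\zeta|^2)=K\nu^2$, and let $\ell=1-1/K$. With $a_0=1$ we have $|v|^2=K|1+\bar\zeta e^{i\theta_0}/K|^2$. Expanding the logarithm and averaging in $\theta_0$ gives
$$X_0=\tfrac14\langle(1-\ell^2)\operatorname{Re}\zeta^2\rangle,\qquad X_i=\tfrac12\big\langle(\log K-\ell)\,v'\cdot v_i^*+(1-\ell)s_i\nu\sin\theta_i\big\rangle.$$
Since $\ell=\nu^2/(1-|\zeta|^2)+O(\nu^4)$, we get $8X_0=\sum s_j^2b_j^2+O(\nu^4)$ and
$$8\dot b_i=(\lambda_i-8X_0)b_i-\Big\langle\frac{4s_i\nu^3\sin\theta_i}{1-|\zeta|^2}-\frac{2\nu^4\,v'\cdot v_i^*}{(1-|\zeta|^2)^2}\Big\rangle+O(s_i\nu^5)+O(\nu^6).\tag{3.1}$$
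The remainders are means of analytic functions divisible by the indicated factors, so the expansions may be differentiated.

For a single small wave, (3.1) reads
$$8\dot b=b\big(\lambda-s^2(1+\tfrac32s^2)b^2+O(b^4)\big).\tag{3.2}$$
For $s\ne0$ and small $\lambda>0$, its small positive equilibrium is a state, which we call $B(s,\lambda)$.

### 3.2. Removing the auxiliary wave

**Lemma 3.** For each $s_*>0$ there are $\lambda_*>0$ and $N_*\in\mathbb N$ with the following property. Suppose $|s|\ge s_*$ and $0<\lambda<\lambda_*$. Then finite chains lead from $B(s,\lambda)$ to states consisting of the same carrier and $N_*$ other waves, whose directions and detunings are arbitrarily close to those of the carrier.

*Proof.* We first fix $M$ large and then take $\delta$ small. A *cluster* with parameters $(q,\phi,\Lambda)$, where $\phi\ge3.1$, consists of $N=\lfloor3M^2q^2/(2\phi)\rfloor$ identical waves with $c_i>0$ and
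$$s_i=\delta Mq,\qquad\lambda_i=\delta^2+\delta^4(3M^2q^2+\Lambda).$$

*Step 1: the equations for two clusters.* Put
$$I_i=M^2q_i^2b_i^2,\qquad J=\sum I_i,\qquad U=\sum I_i/q_i,\qquad T=\sum I_i/q_i^2.$$
We work near the invariant plane on which amplitudes are equal within each cluster, and assume $J\le1.01$. There $b_i=O(M^{-2})$ and $\sum b_i\le(3J/3.1)^{1/2}<0.99$. For fixed $M$, (3.1) becomes
$$8\dot b_i=b_i\big(\lambda_i-8X_0-\delta^4W_i+O(\delta^6)\big),\qquad8X_0=\delta^2J+O(\delta^4),\tag{3.3}$$
with $W_i$ independent of $\delta$. We claim that
$$W_i=M^2q_i^2\big(3J-\tfrac32I_i\big)+3q_i^2(JT+U^2)+6q_iJU+O(M^{-2}),\tag{3.4}$$
and that the error bound survives an application of $b_j\partial_{b_j}$.

To see this, let
$$Y=(Y_0,Y_1,Y_2)=\sum Mb_j(q_j\sin\theta_j,\ \cos\theta_j,\ \sin\theta_j).$$
This is a sum of $O(M^2)$ independent symmetric vectors of size $O(M^{-1})$. So its moments are bounded, and its fourth cumulants are $O(M^{-2})$. We have $\nu=\delta Y_0$, and $\zeta=(Y_1+iY_2)/M$ at $\delta=0$. Therefore
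$$W_i=\frac{4Mq_i}{b_i}\langle Y_0^3\sin\theta_i\rangle+\frac1{Mb_i}\Big\langle\frac{4q_iY_0^3(Y_1^2+Y_2^2)\sin\theta_i}{1-|\zeta|^2}-\frac{2Y_0^4(Y_1\cos\theta_i-Y_2\sin\theta_i)}{(1-|\zeta|^2)^2}\Big\rangle.$$
The first term equals $M^2q_i^2(3J-\frac32I_i)$ exactly.

In the second term, the denominators are bounded below and equal $1+O(|Y|^2/M^2)$. The mean is odd in $Mb_i$, so Taylor expansion in $Mb_i$ shows that this term is
$$6q_i^2\langle Y_0^2(Y_1^2+Y_2^2)\rangle+8q_i\langle Y_0^3Y_2\rangle+O(M^{-2}).$$
The nonzero covariances are $\langle Y_0^2\rangle=J/2$, $\langle Y_1^2\rangle=\langle Y_2^2\rangle=T/2$ and $\langle Y_0Y_2\rangle=U/2$. Wick's formula gives (3.4).

Finally, the second term is even in each $Mb_j$, with bounded second derivative in that variable. The same is true of $J,T,U$. So applying $b_j\partial_{b_j}$ to any of them gives $O(M^{-2})$. This proves the claim.

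*Step 2: replacing one cluster by another.* The carrier and one cluster have a symmetric equilibrium with $J=1+O(\delta^2)$, attracting in the $J$ direction. By (3.4), perturbations of the cluster amplitudes with zero sum have eigenvalue $\frac{\delta^4}8(2\phi+o(1))\neq0$. So this equilibrium is a state.

Take an old cluster $(q,\phi,\Lambda)$ and a new cluster $(rq,\phi',\Lambda')$. Let $w$ be the fraction of $J$ carried by the new one. In the symmetric plane,
$$4\dot J=\delta^2J\big(1-J+O(\delta^2)\big),$$
so a strip $|J-1|\le C\delta^2$ is forward invariant. In that strip,
$$4\dot w=\delta^4w(1-w)\big(\Lambda'-\Lambda+h(w)+o(1)\big),$$
where $o(1)=O(M^{-2})+O_M(\delta^2)$ and
$$h(w)=\phi'w-\phi(1-w)+3(1-r^2)\Big[1-w+\frac w{r^2}+\Big(1-w+\frac wr\Big)^2\Big]+6(1-r)\Big(1-w+\frac wr\Big).$$

Suppose that $\Lambda'-\Lambda+h>0$ on $[0,1]$. Then an orbit in the plane runs from the old state, a saddle, to the new state, a sink.

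This orbit is a connection in the full system. Indeed, by permutation symmetry, the variational equation normal to the plane splits into scalar equations belonging to the two clusters. A scalar equation violates transversality only if it is stable at the source and unstable at the target. But those of the new cluster are unstable at the source, and those of the old cluster are stable at the target.

*Step 3: a cycle that lowers $\Lambda$.* Use the following six clusters in order.

| $q$ | $1$ | $1/2$ | $-2^{-3/4}$ | $2^{-1/2}$ | $-2^{-1/4}$ | $1$ |
|---|---|---|---|---|---|---|
| $\phi$ | $3.1$ | $3.1$ | $20.35$ | $3.1$ | $20.35$ | $3.1$ |
| $\Lambda$ | $0$ | $-4.39$ | $-11.93$ | $-2.22$ | $-9.76$ | $-0.05$ |

In the first replacement $r=1/2$. Then $h$ is increasing and $h(0)=4.4$.

In the other four, $r=-2^{1/4}$. Then $h$ is concave, and
$$h(0)=12-6r^2-6r-\phi>10.649-\phi,\qquad h(1)=\phi'+6r^{-2}+6r^{-1}-12>\phi'-12.803.$$
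So $h>7.547$ when $(\phi,\phi')=(3.1,20.35)$, and $h>-9.703$ when $(\phi,\phi')=(20.35,3.1)$. The corresponding increments of $\Lambda$ are $-7.54$ and $9.71$.

Thus $\Lambda'-\Lambda+h>0.005$ in all five replacements. We fix $M$ so that all five connections exist for every small $\delta$.

Define $\delta_+>0$ by
$$\delta_+^2+3M^2\delta_+^4=\delta^2+(3M^2-0.05)\delta^4.$$
Give the last cluster $s_i=\delta_+M$, keeping its $N$ and $\lambda_i$. This changes its $q$ by $O(\delta^2)$, which does not affect the argument. The last state is then exactly the first state with $\delta_+$ in place of $\delta$.

Iteration drives $\delta$ to $0$. Along the way $s_i=O(\delta)$ and $\kappa_i-\kappa_0=O(\delta^2)$.

*Step 4: entering the cycle.* Add the first cluster of the table to $B(s,\lambda)$, with $\delta^2=2\lambda$. Let $y=|s|b/\delta$ be the rescaled amplitude of the old small wave, and let $J$ refer to the cluster.

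In the time $\delta^2\tau/8$, where $\tau$ is the time of (2.1), the system (3.1) converges in $C^1$ as $\delta\to0$ to
$$b_i'=b_i(1-J-y^2),\qquad y'=y\Big(\frac12-J-y^2-s^2\Big\langle\frac{6Y_0^2+\frac32y^2}{1-|\zeta|^2}\Big\rangle\Big).$$
In the symmetric plane the old state is a saddle. Along its unstable orbit $J\le1$, and $y/b_i\to0$ exponentially. So the orbit tends to the sink $J=1$, $y=0$.

This orbit persists for small $\delta$, uniformly for $|s|\ge s_*$. The normal directions are handled as in Step 2. ∎

### 3.3. Exchanging the carrier

**Lemma 4.** There is $s_*>0$ with the following property. For every $\lambda_*>0$ there are $\mu>0$ and a chain from a single wave with detuning $-\mu$ to a state $B(s',\lambda')$ whose carrier has detuning $0$, with $|s'|\ge s_*$ and $0<\lambda'<\lambda_*$.

*Proof.* Take three waves
$$\eta_1=(\cos\alpha,\sin\alpha),\qquad\eta_2=(\cos\alpha,-\sin\alpha),\qquad\eta_3=(c,s),\quad s>0,$$
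with $\kappa_1=\kappa_2=0$ and $\kappa_3=s^2/4-\lambda/8$. In the chart $a=(\frac{1-y}2,\frac{1+y}2,b)$ the system is
$$\dot y=F(y,b,\alpha)=2(a_1X_2-a_2X_1),\qquad\dot b=b\,\beta(y,b,\alpha),$$
with $F\in C^{1,1/4}$ and $\beta$ continuous. We choose $c,b_2,\lambda,b_1,\alpha$ in this order.

*Step 1: for $c$ close to $1$, $F_\alpha(0,b,0)>0$ for all small $b>0$.* Write $\theta_{1,2}=\theta\pm\varphi$, and put
$$A=\cos\theta\cos\theta_3+c\sin\theta\sin\theta_3,\qquad A'=\sin\theta\cos\theta_3-c\cos\theta\sin\theta_3,$$
$$m=(1-A^2)^{1/2}=(A'^2+s^2\sin^2\theta_3)^{1/2}.$$
At $y=\alpha=0$ we have $|v|^2=(\cos\varphi+bA)^2+b^2m^2$. Differentiating $X_2-X_1$ in $\alpha$ gives
$$\frac{F_\alpha(0,b,0)}{2bs}=\langle\log|v|\,\sin\theta_3\sin\theta\cos\varphi\rangle+\Big\langle\sin\theta_3\cos\theta\sin^2\varphi\,\frac{(\cos\varphi+bA)\sin2\theta-bA'\cos2\theta}{|v|^2}\Big\rangle.$$
The first mean tends to $0$ with $b$. For the second, take real and imaginary parts of
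$$\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2\varphi\,d\varphi}{\cos\varphi-z}=-z+i\sqrt{1-z^2}=i+O(b),\qquad z=b(-A+im).$$
The limit as $b\to0$ is $-\langle\sin\theta_3\cos\theta\cos2\theta\,A'/m\rangle$. As $c\to1$ we have $A'/m\to\operatorname{sgn}\sin(\theta-\theta_3)$, so this limit tends to $1/(2\pi)$. Fix $c<1$ for which it is positive, and let $s_*=s/2$.

*Step 2: the system at $\alpha=0$.* The first two waves combine into one of amplitude $R=|a_1+a_2e^{i\psi}|$, where $\psi=\theta_1-\theta_2$. Averaging at fixed $\psi$ gives
$$X_1=\langle n(b/R)(a_1+a_2\cos\psi)\rangle,\qquad X_3=b\langle n(R/b)\rangle,$$
and the symmetric formula for $X_2$. Hence
$$F=-2y\langle n(b/R)\cos\psi\rangle,\qquad\beta=\frac\lambda8+\Big\langle n(R/b)-\frac{s^2}4\Big\rangle-\langle n(b/R)(1+\cos\psi)\rangle.$$

By Lemma 2, there is $r_0>0$ such that $n'>0$ on $(0,r_0]$, and $n(r)<n(r')$ whenever $r\le r_0$ and $r<r'$. Fix $b_2\le r_0/\sqrt2$ so small that Step 1 applies on $(0,b_2]$. We also require that the bracket in (3.2) have negative derivative there, for all small $\alpha$.

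When $\cos\psi>0$ we have $R\ge1/\sqrt2$. Comparing $\psi$ with $\psi+\pi$ shows that, for $0<b\le b_2$,
$$F(y,b,0)>0\quad(0<y<1),\qquad F_y(0,b,0)>0.\tag{3.5}$$
Direct differentiation gives $F_y(1,b,0)=-bn'(b)/2<0$.

Lemma 2 also gives $\beta(y,0,0)=\lambda/8$, while $\beta(y,b_2,0)-\lambda/8$ is negative and independent of $\lambda$. Choose $\lambda\in(0,\lambda_*)$ small, and then $b_1\in(0,b_2)$, so that for $|y|\le1$ and small $\alpha$,
$$\beta<0\ \text{ at }b=b_2,\qquad\beta>\lambda/16\ \text{ for }0\le b\le b_1.$$

*Step 3: a trapping region.* Let $\alpha>0$ be small. We always have $F(1,b,\alpha)=0$. Steps 1 and 2 and $C^1$ continuity therefore give $F>0$ on $[0,1)\times[b_1,b_2]$.

So the rectangle $[0,1]\times[b_1,b_2]$ is forward invariant, and $y\to1$ in it. By (3.2), every orbit in it converges to a hyperbolic sink $B(s',\lambda')$. The carrier of this state is wave $2$, and $(s',\lambda')=(s,\lambda)+O(\alpha)$.

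*Step 4: reaching the trapping region.* By Lemma 2, the point $E$ given by $y=b=0$ is a hyperbolic saddle, attracting along $b=0$. We show that its unstable orbit has $y>0$ when it reaches $b=b_1$.

Write $F(y,b,\alpha)=F(0,b,\alpha)+y\,\sigma(y,b,\alpha)$. Lemma 2 gives $\sigma\le0$ at $b=0$. Also $F(0,b,0)=F(0,0,\alpha)=0$. Hence $C^{1,1/4}$ regularity yields
$$-C\le\sigma\le Cb^{1/4},\qquad|F(0,b,\alpha)|\le C\alpha b^{1/4}.$$
Parametrizing the orbit by $b$, we have
$$y(b_1)=\int_0^{b_1}\exp\Big(\int_b^{b_1}\frac{\sigma}{\beta}\,\frac{db'}{b'}\Big)\frac{F(0,b,\alpha)}{\beta}\,\frac{db}b.$$
The interval $[b_1/2,b_1]$ contributes at least $c_1\alpha$, with $c_1>0$. An interval $(0,b_0)$ contributes at least $-C\alpha b_0^{1/4}$. Fix $b_0$ with $Cb_0^{1/4}<c_1$. By Step 1, the remaining contribution is positive for small $\alpha$. So $y(b_1)>0$, and we obtain an orbit from $E$ to the sink.

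*Step 5: gaining detuning.* In the system of waves $1$ and $2$, the ratio $r=a_2/a_1$ satisfies $\dot r=(1-r^2)D(r)$. So an orbit runs from the source $r=0$ to the sink $E$.

Both transverse orbits persist when $\kappa_1$ is changed to $-\mu$, for small $\mu>0$. The equation becomes $\dot r=-\mu r+(1-r^2)D(r)$. Then $E$ has $r\ne1$, so it is a state. ∎

*Proof of Proposition A.* Apply Lemma 4 and then Lemma 3. Add one more wave, with the carrier's direction and detuning $-\mu/2$.

The old waves are as close as we wish to direction $\eta_2$ and detuning $0$, and their number is fixed. By Lemma 1 we may assume $|X_i|\le\mu|a_i|/10$ for all waves, and $|\kappa_i|\le\mu/10$ for the old ones. Then every old amplitude decays exponentially relative to the new one. This gives a connection to the new single wave, which is a sink.

The chain starts at detuning $-\mu$ and ends at detuning $-\mu/2$. ∎

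## 4. A planar lattice containing the waves

Put $\varepsilon=p-2$. We now place all the waves of the chain in one lattice of $\mathbb R^2$. Their directions have positive first coordinate.

Assign distinct odd primes $p_i$ to the waves. For small $h>0$, the Chinese remainder theorem gives integers $0<j_i<1/h$ with
$$j_i\equiv1\pmod{2p_i},\qquad j_i\equiv0\pmod{p_k}\quad(k\ne i),$$
such that $j_ih$ is as close as we wish to the first coordinate of $\eta_i$.

Choose $h$ so that $1/h\notin\mathbb Z$ and the numbers $y_j=(1-j^2h^2)^{1/2}$, $1\le j<1/h$, are rationally independent. This excludes only countably many $h$, since these functions of $h$ have distinct branch points. By persistence of the chain, we may assume
$$\eta_i=(j_ih,\ e_iy_{j_i}),\qquad e_i=\pm1.$$

Let $\vartheta>0$ be small. In §§4–5, constants in the estimates are independent of $\vartheta$ and $\varepsilon$ unless stated otherwise. We let $\varepsilon\to0$ with $\vartheta$ fixed.

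By Kronecker's theorem there is $L=\vartheta/|\varepsilon|+O(|\varepsilon|^{-1/2})$ such that, modulo $1$,
$$e_iLy_{j_i}=j_i\sqrt2-e_i\operatorname{sgn}(\varepsilon)\,\vartheta\kappa_i/y_{j_i}+o(1),\qquad Ly_j=o(1)\ \text{ for the other }j.$$
Define the lattice
$$\Gamma=\{(jh,\ (k+j\sqrt2)/L):j,k\in\mathbb Z\}.$$
It contains points $\xi_i=\eta_i+O(\varepsilon)$, on the lines $j=j_i$, with
$$k_i:=|\xi_i|=1+\varepsilon\kappa_i+o(\varepsilon).$$

Let $\Gamma'$ consist of the points of $\Gamma$ with $j$ odd, other than the $\pm\xi_i$. Only finitely many of the lines meet the unit circle, and all do so transversally. Since $2j\sqrt2\notin\mathbb Z$, each crossing is at distance at least $c/L$ from $\Gamma'$. Hence the number of $\xi\in\Gamma'$ with $||\xi|-1|\le r$ is zero for $r<c/L$, and is always at most $CL(r+r^2)$.

For $\xi\in\Gamma'$, use the following fundamental solution of $\partial_t^2-|\xi|^2$:
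$$G_\xi(t)=-\frac{e^{-|\xi||t|}}{2|\xi|}\quad(|\xi|>1),\qquad G_\xi(t)=\mathbf 1_{t<0}\frac{\sinh(|\xi||t|)}{|\xi|}\quad(|\xi|<1).$$
Then $e^t|G_\xi(t)|\le|\xi|^{-1}e^{-||\xi|-1||t|}$, and the counting bound gives
$$e^t\Big(\sum_{\xi\in\Gamma'}|G_\xi(t)|^2\Big)^{1/2}\le C(L/|t|)^{1/2}e^{-c|t|/L}.\tag{4.1}$$
Let $\mathcal G$ be the corresponding right inverse of $\Delta_{t,x}$ on functions with $x$-spectrum in $\Gamma'$.

For a set $I$ of waves, let $\mathcal F_I$ be the class of real functions that

- are even in $x$,
- change sign under the shift of $x$ by $(\pi/h,0)$, and
- have $x$-spectrum in the group generated by $\{\xi_i:i\in I\}$.

This class is defined by symmetries of the $p$-Laplacian. By the congruences, the group contains no $\xi_k$ with $k\notin I$.

Write $[\cdot]$ for the mean in $x$. The $\eta_i$ are rationally independent, so each fixed integer relation among the $\xi_i$ fails for small $\varepsilon$. By Weyl's criterion,
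$$\text{the joint law of the phases }\xi_i\cdot x\text{ tends to that of independent uniform phases.}\tag{4.2}$$

## 5. Realizing the chain by p-harmonic functions

**Proposition B.** Let $\vartheta$ and then $|\varepsilon|>0$ be sufficiently small.

1. To each state $S$ of the chain there corresponds a smooth $p$-harmonic function $R_S=e^{-\gamma_St}F_S(x)$, with $\gamma_S>1/2$ and $\nabla R_S\ne0$ everywhere.
2. To each connection $S\to S'$ there corresponds a $p$-harmonic $u\in C^1(\mathbb R^3)$ with $u(t,\cdot)\not\equiv0$ for all $t$. For some $c_\pm>0$, the difference $e^{\gamma_\pm t}(u-c_\pm R_\pm)$ tends to $0$ with all derivatives, at a fixed exponential rate, as $t\to\pm\infty$. Here $(R_-,R_+)=(R_S,R_{S'})$ if $\varepsilon>0$, and the order is reversed if $\varepsilon<0$.
3. For a single wave $\xi$, $R_S$ is a positive multiple of $\mathcal W(|\xi|t,\xi\cdot x)$, where $\mathcal W$ depends only on $p$.

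Each of these functions lies in $\mathcal F_I$, where $I$ is the set of waves involved.

*Proof.* Fix a connection $a(\tau)$, with set of waves $I$. We also allow $a(\tau)$ to be the constant orbit at a state. Let $\Pi_\omega$ be the projection onto $\omega^\perp$, and write $\theta_i=\xi_i\cdot x$. The norm $\|\cdot\|$ is the supremum of the $L^4$ norms over unit cubes, or over unit intervals for functions of $t$.

*Step 1: shadowing.* By hyperbolicity and transversality, the variational operator along $a(\tau)$ has a right inverse with kernel $O(e^{-c|\tau-\tau'|})$; see [Pa].

Consider a forcing $\beta:\mathbb R\to\mathbb R^I$ with $\|\beta\|\le\varrho$, where $\varrho$ is small. In the time $\tau=\varepsilon t$, its $L^1$ norm on unit intervals is $O(\varrho)$. The contraction principle, applied with this right inverse, gives a solution $\omega=\mathcal S\beta$ on the unit sphere of
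$$\omega'=\varepsilon\big(Z(\omega)+\Pi_\omega\beta\big),\qquad\sup_t|\omega(t)-a(\varepsilon t)|\le C\varrho.$$
By Arzelà–Ascoli and uniqueness of the fixed point, $\mathcal S$ sends weak local convergence to locally uniform convergence.

*Step 2: reconstructing $u$.* Let $\omega(t)$ be a continuous curve on the unit sphere, and let $g\in\mathcal F_I$ with $\|g\|\le C_0$. Put $g_i=[g\cos\theta_i]$. Define $\rho$, $z_i$ and $\psi$ by $\rho(0)=1$ and
$$\frac{\rho'}\rho=\sum_i\omega_i\Big(-k_i\omega_i+\frac{\varepsilon g_i}{k_i}\Big),\qquad z_i(t)=\frac\varepsilon{k_i}\int_t^\infty e^{k_i(t-s)}\rho g_i\,ds,$$
$$\psi=-\varepsilon\,\mathcal G\Big(\rho\big(g-2\textstyle\sum_ig_i\cos\theta_i\big)\Big).$$
Set
$$u=\sum(\rho\omega_i+z_i)\cos\theta_i+\psi,\qquad u^\sharp=\sum k_i(z_i-\rho\omega_i)\cos\theta_i+\psi_t.$$
Let $P=\rho^{-1}(u^\sharp,\nabla_xu)$, with first component $P_0$. Let $H$ be the symmetric trace-free matrix whose $xx$ block is $\rho^{-1}D_x^2u$ and whose $tx$ block is $\rho^{-1}\nabla_xu^\sharp$. Write
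$$(P,H)=\mathbf j(\omega,\theta)+E,$$
where $E$ collects the terms containing $z_i$ and $\psi$. Up to $O(\varepsilon)$, $\mathbf j$ is the pair in Lemma 1(3).

We have
$$\big|\log(\rho(s)/\rho(t))+s-t\big|\le C|\varepsilon|(1+|s-t|).$$
Since $|\varepsilon|L\approx\vartheta$ is small, the exponential in (4.1) absorbs this loss. Put
$$\mathsf k_l=\Big(\frac L{1+|l|}\Big)^{1/2}e^{-c|l|/L},\qquad\text{so that}\quad|\varepsilon|\sum_{l\in\mathbb Z}\mathsf k_le^{|\varepsilon l|}\le C\vartheta.\tag{5.1}$$
By (4.1), Cauchy–Schwarz in $\xi$ and Hölder's inequality in $t$, we get $|\psi|\le C|\varepsilon|\rho\sum\mathsf k_l$. Also $|z_i|\le C|\varepsilon|\rho$. Interior $W^{2,4}$ estimates and the embedding $W^{2,4}\subset C^{1,1/4}$ now give
$$E=O(\vartheta).\tag{5.2}$$
Here and below, the $P$ part of $E$ is measured in $L^\infty$ and the $H$ part in $\|\cdot\|$.

For $\sigma\ge0$ put
$$N_\sigma(P,H)=\frac{H[P,P]}{|P|^2+\varepsilon P_0^2+\sigma}.$$
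Call the pair $(\omega,g)$ *exact* if
$$\omega'=\Pi_\omega\big(-k_i\omega_i+\varepsilon g_i/k_i\big)_{i\in I},\qquad g=N_0(P,H)\ \text{ a.e. on }\{P\ne0\}.\tag{5.3}$$
For an exact pair, differentiation gives $u_t=u^\sharp$ and $\Delta u=-\varepsilon\rho g$. Hence $u\in W^{2,4}_{\rm loc}$ and $D^2u=\rho H+(\Delta u)\,e_t\otimes e_t$. The second condition in (5.3) therefore says that
$$\Delta u+\varepsilon|\nabla u|^{-2}D^2u[\nabla u,\nabla u]=0\quad\text{where }\nabla u\ne0.$$
So $u\in C^1$, and $u$ is a smooth solution of $\Delta_pu=0$ off its critical set.

By [JLM], a continuous function is $p$-harmonic if it satisfies the viscosity inequalities for test functions with nonzero gradient. Thus $u$ is $p$-harmonic on $\mathbb R^3$. Its coefficients of $\cos\theta_i$ are $\rho(\omega_i+O(\varepsilon))$, so $u(t,\cdot)\not\equiv0$.

*Step 3: existence of an exact pair.* Fix $C_0>2\sup|\mathbf j|+1$, the same for the whole chain. For small $\sigma>0$, map $(\beta,g)$ to $(\beta^+,g^+)$, where $\omega=\mathcal S\beta$ and
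$$g^+=N_\sigma(P,H),\qquad\beta_i^+=\Big(\kappa_i-\frac{k_i-1}\varepsilon\Big)\omega_i+\frac{g_i^+}{k_i}-\frac{\omega_i}2-X_i(\omega).$$
By (5.2), $\|g^+\|\le C_0$.

The expression $N_\sigma$ is linear in $H$ with bounded coefficients, and these are smooth away from $P=0$. The set of phases where $|v|$ is small has small measure, uniformly in $\omega$. So (4.2), (5.2) and Lemma 1(3) give $\|\beta^+\|\le\varrho$ when $\vartheta$, $\varepsilon$ and $\sigma$ are small.

The map thus preserves the convex set $\{\|\beta\|\le\varrho,\ g\in\mathcal F_I,\ \|g\|\le C_0\}$, which is compact and metrizable for weak local convergence. The map is continuous, because weak convergence of $(\beta,g)$ gives locally uniform convergence of $\omega,\rho,P$ and weak convergence of $H$. The Schauder–Tychonoff theorem gives a fixed point.

Let $\sigma\to0$ along a weakly convergent subsequence. The same convergences yield an exact pair with $|\omega(t)-a(\varepsilon t)|\le C\varrho$.

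*Step 4: comparison near a state.* Take two exact pairs with $\omega$ and $\tilde\omega$ within $C\varrho$ of an endpoint $a_*$ for $t\ge0$. Since $a_*$ is a state, $|P|$ and $|\tilde P|$ are bounded below there.

Let $d_l$, $e_l$ and $f_l$ be the sizes on $\{l\le t\le l+1\}$ of $\omega-\tilde\omega$, $g-\tilde g$ and $E-\tilde E$, respectively. These are bounded sequences. For $l\ge0$,
$$e_l\le C(d_l+f_l),\qquad f_l\le C|\varepsilon|\sum_{m\in\mathbb Z}\mathsf k_{l-m}(d_m+e_m),$$
$$d_l\le Ce^{-c|\varepsilon|l}+C|\varepsilon|\sum_{m\ge0}e^{-c|\varepsilon||l-m|}f_m.$$

The first estimate follows from the smoothness of $N_0$ in $P$ and its linearity in $H$.

The second is proved like (5.2), after decreasing $c$ in $\mathsf k$. One uses that the two values of $\log(\rho(s)/\rho(t))$ differ by at most $C|\varepsilon|\sum(d_m+e_m)$, summed over the unit intervals between $s$ and $t$.

For the third, substitute $g=N_0(\mathbf j+E)$ in (5.3) to get an equation $\omega'=\varepsilon\mathcal Z(\omega,E(t))$. By (4.2) and (5.2), $D_\omega\mathcal Z$ is close to the hyperbolic matrix $DZ(a_*)$, in $L^1$ on unit intervals. Exponential dichotomies persist under such perturbations, and variation of constants gives the estimate.

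Now take suprema over $l\ge0$ with the weight $\min(e^{c'|\varepsilon|l},Q)$, where $c'>0$ is small. By (5.1), the weighted suprema satisfy
$$d+e\le C+Cf,\qquad f\le C+C\vartheta(d+e).$$
For small $\vartheta$ they are bounded independently of $Q$. Hence the two pairs approach each other exponentially. The same holds on a negative half-line.

If both pairs stay near $a_*$ on the whole line, the unweighted estimates hold without the constant terms. The two pairs then coincide.

*Step 5: conclusion.* Apply Step 3 to the constant orbit at a state $S$, using only the waves of $S$. Exactness is invariant under translation in $t$. By the uniqueness in Step 4, the resulting pair is independent of $t$. This gives $R_S$, with $\gamma_S=1+O(\varepsilon)$.

This pair is also exact for any larger set of waves, because its spectrum contains none of the additional $\xi_k$. So Step 4 compares it with the solution of each adjacent connection. In particular $\rho'/\rho+\gamma_S$ decays exponentially in $L^1$ on unit intervals, and $e^{\gamma_St}\rho$ has a positive limit. This proves (2) in $C^{1,1/4}$. The gradients do not vanish near the ends, so Schauder estimates give all derivatives.

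For a single wave, $R_S=e^{-\gamma t}f(\gamma\,\xi\cdot x/|\xi|)$ with $f$ even and $f(0)>0$. The equation $\Delta_pR_S=0$ is Wolff's equation
$$\big((p-1)f'^2+f^2\big)f''+\big((2p-3)f'^2+(p-1)f^2\big)f=0.$$
Its even solution is unique up to a factor. The least period of $R_S$ in the direction $\xi$ is $2\pi/|\xi|$, so $\gamma/|\xi|$ depends only on $p$. This proves (3). ∎

## 6. Proofs of the theorems

Fix $p$ as in Proposition B. From now on, constants may depend on $p$.

Order the chain forwards if $\varepsilon>0$ and backwards if $\varepsilon<0$. Since $|\xi_i|=1+\varepsilon\kappa_i+o(\varepsilon)$, in both cases the last wave has larger frequency than the first.

We thus have $p$-harmonic functions $u_1,\dots,u_N$, where $u_j$ joins $R_{j-1}$ at $t=-\infty$ to $R_j$ at $t=+\infty$. Up to a positive factor,
$$R_N(t,x)=R_0(\Theta t,\Theta Ox),\qquad\Theta>1,\quad O\in SO(2).\tag{6.1}$$

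**Proof of Theorem 2.** Since $\gamma_N=\Theta\gamma_0>\gamma_0$, some $j$ has $\gamma_j>\gamma_{j-1}$. Take $u=u_j$ and $\gamma$ between these two rates. ∎

**Proof of Theorem 1.** It suffices to take $d=3$, since we can add variables on which nothing depends.

*Step 1: cutting off.* For large $T$, use a cutoff in $t$ to replace $u_j$ by its asymptotic profiles $c_\pm R_\pm$ for $\pm t\ge T+1$, leaving it unchanged for $|t|\le T$.

Consider either transition slab, and divide by the constant $c_\pm e^{\mp\gamma_\pm T}$. The resulting function $u$ is smooth and periodic there. It has bounded derivatives and $|\nabla u|\ge c$, uniformly in $T$. The error $e=\Delta_pu$ is supported strictly inside the slab, and
$$\|e\|_{C^m}\le C_me^{-cT}\quad\text{for all }m.$$

*Step 2: absorbing the error in a metric.* The error changes sign under a shift in $x$, so $[e]=0$ for each $t$. Solve $\Delta_x\varphi=e$ with $[\varphi]=0$. Then
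$$\Phi=|\nabla u|^{p-2}\nabla u-(0,\nabla_x\varphi)$$
is divergence free. Put $P=\nabla u$, $Q=(P\cdot\Phi)^{(2-p)/p}\Phi$, and
$$A=\frac{Q\otimes Q}{P\cdot Q}+\frac{|P|}{(P\cdot Q)^{1/2}}\Big(\mathrm{Id}-\frac{P\otimes P}{|P|^2}\Big).$$
Then $\det A=1$, $AP=Q$, and $(AP\cdot P)^{(p-2)/2}AP=\Phi$. So $u$ is $p$-harmonic for the metric $\mathbf g=A^{-1}$. The tensor $\mathbf g-\mathrm{Id}$ is supported in the slab and is $O(e^{-cT})$ in every $C^m$.

*Step 3: alternatively, absorbing the error in a potential.* We first make the error vanish to infinite order on $\{u=0\}$.

Put $u^{(0)}=u$. Given $\Delta_pu^{(k)}=e_ku^k$ with $e_k$ smooth, set
$$u^{(k+1)}=u^{(k)}+\varphi_ku^{k+2},\qquad\varphi_k=-\frac{e_k}{(p-1)(k+1)(k+2)|\nabla u|^p}.$$
Expanding $\Delta_p$ shows that $\Delta_pu^{(k+1)}$ is a smooth multiple of $u^{k+1}$. Every $\varphi_k$ is defined near $\{u=0\}$, and all are supported in one closed $t$-interval inside the slab.

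Fix $K$. For large $T$, the $\varphi_k$ with $k<K$ are defined on the whole slab and are $O(e^{-cT})$ in every $C^m$. As in Borel's lemma, take a cutoff $\chi$ equal to $1$ near $0$ and put
$$\tilde u=u^{(K)}+\sum_{k\ge K}\varphi_ku^{k+2}\chi(u/\delta_k).$$
The $k$-th term is $O_k(\delta_k)$ in $C^{k+1}$. For sufficiently small $\delta_k$, the sum converges in $C^\infty$ and is at most $e^{-cT}$ in $C^{K+1}$.

Then $\tilde u$ has the same zeros as $u$. Moreover $\Delta_p\tilde u$ vanishes to infinite order on them and is $O_K(e^{-cT})$ in $C^{K-1}$. Since $p<3$, Taylor's formula shows that
$$V=\frac{\Delta_p\tilde u}{|\tilde u|^{p-2}\tilde u}$$
extends smoothly across the zeros, with $\|V\|_{C^{K-3}}\le C_Ke^{-cT}$.

Let $K=K(T)\to\infty$ slowly enough. Then $\|V\|_{C^m}\le e^{-cT/2}$ for each fixed $m$ and all sufficiently large $T$.

*Step 4: one round.* Both equations are invariant under multiplication of $u$ by a constant. Translating $R_j$ in $t$ multiplies it by a constant. So the corrected functions, restricted to $|t|\le T+2$, can be placed end to end.

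This gives a solution $U_T$ on $[0,\ell_T]\times\mathbb R^2$, where $\ell_T=N(2T+4)$, with the following properties.

- Near $t=0$, $U_T=R_0$.
- Near $t=\ell_T$, by (6.1), $U_T=A_TR_0(\Theta(t-\ell_T),\Theta Ox)$ with $0<A_T\le Ce^{-T}$.
- $|U_T|+|\nabla U_T|\le C$.
- The perturbation ($V$ or $\mathbf g-\mathrm{Id}$) vanishes near both ends. For each $m$ it is $O(e^{-cT/2})$ in $C^m$ as $T\to\infty$.

*Step 5: infinitely many rounds.* Fix a large $k_0$. Let $t_0=0$, $B_0=1$, and
$$T_k=(k+k_0)^2,\qquad t_{k+1}=t_k+\Theta^{-k}\ell_{T_k},\qquad B_{k+1}=A_{T_k}B_k.$$
Because $\Theta>1$, the limit $t_\infty=\lim t_k$ is finite. Define
$$u(t,x)=B_k\,U_{T_k}\big(\Theta^k(t-t_k),\ \Theta^kO^kx\big)\qquad(t_k\le t\le t_{k+1}).$$
Set $u=R_0$ for $t\le0$ and $u=0$ for $t\ge t_\infty$. The pieces agree near every $t_k$. Transform the coefficients accordingly, and let the perturbation be zero outside $[0,t_\infty]$.

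On the $k$-th layer, the perturbation has $C^m$ norm $O(\Theta^{k(m+3)}e^{-cT_k/2})$, which tends to $0$ for every $m$. So it extends smoothly by zero across $t=t_\infty$.

On the same layer, $|u|+|\nabla u|\le C\Theta^kB_k\to0$. So $u\in C^1(\mathbb R^3)$, and its flux is continuous and vanishes on $t=t_\infty$. Hence $u$ is a weak solution on all of $\mathbb R^3$. By construction $u(t,\cdot)\not\equiv0$ for $t<t_\infty$.

Finally, translate and dilate so that $[0,t_\infty]$ becomes $[-1,0]$. Since $t_\infty=O(k_0^2)$, this costs only a power of $k_0$ in each $C^m$ norm. Taking $k_0$ large makes the perturbation as small as required. ∎
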